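\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cc}{\mathbf c}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dH}{\mathcal H^{\mathrm{rel}}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\Dev}{Dev}
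\DeclareMathOperator{\Roll}{Roll}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Rolling of SLE on curved surfaces, the Loewner potential,\\
and a phase transition at $\kappa=4\sqrt3-4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that chordal $\SLE_\kappa$ is covariant under a transformation that is not conformal, namely rolling without slipping (Cartan development). If $\kappa<4\sqrt3-4\approx2.93$, a planar $\SLE_\kappa$ rolled onto a curved surface is absolutely continuous with respect to the $\SLE_\kappa$ of that surface, until it first hits itself or the boundary. The density is the product of a factor at the tip and the exponential of $\cc/2$ times a difference of Loewner potentials, where $\cc$ is the central charge. Hence the Riemannian Loewner potential proposed by Peltola and Wang acts as an exact Hamiltonian for SLE, also when comparing curves that are not related by a conformal map.

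We also show that the threshold is sharp. For $4\sqrt3-4<\kappa<4$, the development of $\SLE_\kappa$ intersects itself in every time interval on which the curvature does not vanish. In particular, $\SLE_2$ and $\SLE_{8/3}$ can be rolled, and $\SLE_3$ cannot.

\medskip
\noindent\textbf{Keywords:} Schramm--Loewner evolution, Loewner potential, Cartan development, Brownian loop measure, determinants of Laplacians, quasi-invariance

\smallskip
\noindent\emph{Mathematics Subject Classification} (2020): 60J67, 58J52, 58J65, 30C62
\end{abstract}

\tableofcontents

\section{Introduction}

The Schramm--Loewner evolutions $\SLE_\kappa$ \cite{Sch} are random planar curves that describe scaling limits of critical interfaces and, conjecturally, of polymers. Their basic symmetry is conformal invariance. It has a quantitative form, conformal restriction \cite{LSW}: a conformal map defined only near the curve changes its law by an explicit density. This density is expressed through Brownian loop measure, or equivalently through determinants of Laplacians, raised to a power fixed by the central charge $\cc$ \cite{FK,KS,Dub,Law09}.

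Peltola and Wang \cite{PW}, building on the Loewner energy of \cite{Wang}, combined these determinants into one functional, the \emph{Loewner potential} $\mathcal H$. They proved that it governs the large deviations of multichordal $\SLE_{0+}$, and that $-\mathcal H(\gamma)$ is a renormalized mass of the Brownian loops hitting $\gamma$. They then proposed
\[
\mathcal H_{\mathcal S}(\gamma)=\log{\det}_\zeta\Delta_{\mathcal S}-\log{\det}_\zeta\Delta_{\mathcal S\setminus\gamma}
\]
as the potential of a curve on an arbitrary Riemannian surface $\mathcal S$. The picture behind this is the formal expression
\begin{equation}\label{eq:formal}
\text{``}\ \SLE_\kappa^{\mathcal S}(\mathrm d\gamma)\ \propto\ \one\{\gamma\text{ is simple}\}\,\exp\Big(\frac{\cc}{2}\,\mathcal H_{\mathcal S}(\gamma)\Big)\,\mathcal D\gamma\ \text{''}.
\end{equation}
Large deviations test \eqref{eq:formal} as $\kappa\to0$. Conformal restriction tests it at fixed $\kappa$, on pairs of curves related by a conformal map.

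Polymer models suggest that \eqref{eq:formal} contains more. In an off-lattice version of the loop-weighted self-avoiding walk of Kozdron and Lawler \cite{KL}, $\mathcal D\gamma$ is the law of a chain of short geodesic steps with independent uniform turning angles. Written in terms of the angles, this measure is \emph{the same on every surface}. Two chains on different surfaces have the same angles precisely when one is the trace left by the other under rolling without slipping or twisting. So \eqref{eq:formal} predicts that rolling transforms SLE into SLE, up to a difference of potentials. Rolling is not induced by a map between the surfaces, since the image of a point depends on the path leading to it. It is also invisible in the definition of SLE, which uses only the conformal structure.

In this article, we prove that the prediction is correct for $\kappa<\kappa_*$ and false for $\kappa_*<\kappa<4$, where
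\[
\kappa_*:=4\sqrt3-4 .
\]
Throughout, $0<\kappa<4$ and
\[
\cc=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},\quad b=\frac{6-\kappa}{2\kappa},\quad a=\frac8\kappa-1,\quad D=1+\frac\kappa8,\quad \xi=\frac{(4-\kappa)(12+\kappa)}{8\kappa}.
\]
Here $D$ is the dimension of the curve and $2+\xi$ is its interior four-arm exponent. We note that $D+\xi=6/\kappa$, and that each of the inequalities $2\xi>D$ and $\kappa\xi/2>1$ is equivalent to $\kappa<\kappa_*$.

\subsection*{Reminder: Cartan development}

Fix a real function $\sigma\in C_c^\infty(\HH)$, extended by zero to $\CC$, and let $\HH_\sigma$ be the upper half-plane with the metric $e^{2\sigma}|\mathrm dz|^2$. In isothermal coordinates, every smooth metric is locally of this form. Set
\[
A:=2\,\partial_z\sigma,\qquad k:=-(\partial_1^2+\partial_2^2)\sigma=-2\,\partial_{\bar z}A .
\]
The Gauss curvature is $e^{-2\sigma}k$. Let $\alpha$ be a path from $0$ with finite $p$-variation for some $p<2$. Its \emph{development} $\tilde\alpha=\Dev\alpha$ is the planar path given by the Young integrals
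\begin{equation}\label{eq:dev}
X_t=\int_0^tA(\alpha_s)\dd\alpha_s,\qquad \tilde\alpha_t=\int_0^te^{X_s}\dd\alpha_s .
\end{equation}
We have $\Re X_t=\sigma(\alpha_t)$. If $\alpha$ is smooth, the Euclidean speed and curvature of $\tilde\alpha$ are the speed and geodesic curvature of $\alpha$ in $\HH_\sigma$. Given $\tilde\alpha$, the system \eqref{eq:dev} is a Young differential equation for $(\alpha,\Im X)$ whose coefficients are bounded together with their derivatives. Hence $\Dev$ has an inverse, which we denote by $\Roll$. Both maps can be applied to SLE, since it has finite $p$-variation for all $p>D$ \cite{Wer}.

\subsection{Rolling of SLEs}

An \emph{arc} is a continuous injective path $\alpha\colon[0,t]\to\overline\HH$ with $\alpha_0=0$ and $\alpha(0,t]\subset\HH$. We call $\alpha$ \emph{admissible} if both $\alpha$ and $\tilde\alpha$ are arcs. Let $\mu^{\rm loop}$ be Brownian loop measure in $\HH$, normalized as in \cite{PW}. We use the cutoff that corresponds to zeta regularization \cite{APPS,PW}:
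\[
L^\sigma_\delta(\alpha):=\mu^{\rm loop}\Big(\Big\{\ell\ \Big|\ \ell\cap\alpha\ne\emptyset,\ \int e^{2\sigma(\ell_u)}\dd u>\delta\Big\}\Big).
\]
The Loewner potential of a fractal arc is infinite. We therefore work with the difference ``$\mathcal H_{\HH}(\tilde\alpha)-\mathcal H_{\HH_\sigma}(\alpha)$'', that is, with the \emph{relative Loewner potential}
\begin{equation}\label{eq:dH}
\dH(\alpha):=\lim_{\delta\to0}\big(L^\sigma_\delta(\alpha)-L^0_\delta(\tilde\alpha)\big).
\end{equation}
Let $g$ and $\tilde g$ be the mapping-out functions of $\alpha$ and $\tilde\alpha$. The two sides of $\alpha[s,t]$ are sent by $g$ to a real interval. The \emph{tip factor} is the limiting ratio of lengths
\begin{equation}\label{eq:tip}
\Theta(\alpha):=\lim_{s\uparrow t}\frac{|\tilde g(\tilde\alpha[s,t])|}{|g(\alpha[s,t])|}.
\end{equation}

Let $\gamma$ be $\SLE_\kappa$ in $(\HH;0,\infty)$. By conformal invariance, it is also the $\SLE_\kappa$ of $\HH_\sigma$. Let $T$ be the supremum of the times $t$ for which $\gamma[0,t]$ is admissible. Let $\gamma^\sigma$ be the path $\Roll\gamma$, parametrized by its own half-plane capacity for as long as it is an arc, and let $T^\sigma$ be the time at which it ceases to be an arc.

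\begin{thm}\label{thm:main}
Let $0<\kappa<\kappa_*$. Almost surely, $\Dev\gamma$ and $\Roll\gamma$ are locally injective, and the limits \eqref{eq:dH} and \eqref{eq:tip} exist for all the arcs $\gamma[0,t]$ with $0<t<T$. The process
\begin{equation}\label{eq:M}
M_t:=\Theta(\gamma[0,t])^{\,b}\,\exp\Big(\frac{\cc}{2}\,\dH(\gamma[0,t])\Big),\qquad M_0:=1,
\end{equation}
is positive and continuous on $[0,T)$. For every $t>0$ and every measurable $\Psi\ge0$,
\begin{equation}\label{eq:main}
\EE\big[\Psi(\gamma^\sigma[0,t]);\ t<T^\sigma\big]=\EE\big[M_t\,\Psi(\gamma[0,t]);\ t<T\big].
\end{equation}
\end{thm}

The factor $\Theta^b$ accounts for the part of the curve that has not yet been drawn, as it does in \cite{LSW}. No Jacobian appears in \eqref{eq:M}. In this sense, the reference measure $\mathcal D\gamma$ in \eqref{eq:formal} is invariant under rolling.

\subsection{The threshold}

A closed loop of diameter $r$ no longer closes after development: its ends are pulled apart by a distance of order $|k|r^3$. Thus, a self-intersection can be created where the curve forms a loop of size $r$ with a neck narrower than $r^3$. The curve consists of about $r^{-D}$ pieces of size $r$, and each has such a neck with probability about $r^{2\xi}$. This count identifies $\kappa_*$, and we prove that it is sharp.

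\begin{thm}\label{thm:sharp}
Let $\kappa_*<\kappa<4$. Almost surely, $\Dev\gamma$ fails to be injective on every non-trivial time interval on which $k(\gamma_t)\neq0$.
\end{thm}

For $t<T^\sigma$, the arc $\gamma^\sigma[0,t]$ is admissible by construction. The two theorems therefore give a dichotomy.

\begin{cor}
Consider the law of $\gamma^\sigma[0,t]$ restricted to $\{t<T^\sigma\}$. If $\kappa<\kappa_*$, it is absolutely continuous with respect to the law of $\gamma[0,t]$, and for $\kappa=8/3$ the density is $\Theta^{5/8}\one\{t<T\}$. If $\kappa_*<\kappa<4$, the two laws are mutually singular on the set of arcs that meet $\{k\ne0\}$.
\end{cor}

We do not decide the cases $\kappa=\kappa_*$ and $\kappa=4$. The polymer model above serves only as motivation, and we make no claim about its scaling limit.

\subsection{Method and related work}

We concentrate the curvature at cone points on a fine lattice. SLE avoids these points, so the development becomes a conformal map near the curve and \cite{LSW} applies. The difficulty is to pass to the limit, because the neighborhoods on which these maps are conformal shrink onto the curve. We replace them by bi-Lipschitz maps on a fixed neighborhood and show that their metric distortion is summable over all scales and locations. This is where $\kappa<\kappa_*$ enters. The same sum controls both the heat traces and the tip factor.

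Rolling maps Brownian motion to Brownian motion. This is the Eells--Elworthy--Malliavin construction \cite{Hsu}, and Andersson and Driver \cite{AD} used it to justify the analogue of \eqref{eq:formal} for Wiener measure. Werness \cite{Wer} showed that differential equations driven by SLE make sense. To our knowledge, the law of the development of SLE has not been studied. Two other results give the Loewner energy a meaning at fixed $\kappa$. It is an Onsager--Machlup functional for the SLE loop \cite{CW}. Also, SLE welding measures are quasi-invariant under composition with suitable fixed circle homeomorphisms \cite{BJ,FS,Fan}. In the latter works, the deformation is prescribed in a uniformizing coordinate, whereas here it is prescribed by a metric. Our estimate for $\dH$ is in the spirit of the variational formula of \cite{SuW}. Four-arm estimates for SLE appear in \cite{Wu,Zh20,GNQ}. We need a bound without topological constraints that also covers $\kappa\le8/3$, so we include a proof, which borrows the idea of growing two curves towards a point from \cite{Zh20}.

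\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} lists the results that we quote. Sections~\ref{sec:dev} and~\ref{sec:pot} study the development and the relative potential of a fixed arc. Theorem~\ref{thm:main} is proved in Section~\ref{sec:roll}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}, which can be read directly after Section~\ref{sec:hol}. The two appendices contain SLE estimates.

\medskip
\noindent\textbf{Conventions.} Quoted results carry letters and results proved here carry numbers. The letters $c,C$ denote positive constants that may change from line to line. Sums over scales are dyadic, and suprema of functions defined almost everywhere are essential suprema.

\section{Preliminaries}\label{sec:prelim}

\subsection{Young integrals}

We write $\|Y\|_{p;[s,t]}$ for the $p$-variation seminorm. The integral $\int Y\dd Z$ is continuous with respect to the $q$-variation norm of $Y$ and the $p$-variation norm of $Z$ whenever $1/p+1/q>1$, and it obeys the usual rules of calculus \cite[Ch.~6]{FV}. In particular, for $p<2$,
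\begin{equation}\label{eq:young}
\Big\|\int_s^\cdot(Y_u-Y_s)\dd Z_u\Big\|_{p;[s,t]}\le C_p\,\|Y\|_{p;[s,t]}\,\|Z\|_{p;[s,t]} .
\end{equation}

\subsection{Estimates for SLE}

Let $(g_t)$ be the Loewner flow of $\gamma$, so that $\partial_tg_t=2/(g_t-W_t)$ with $W=\sqrt\kappa B$, and put $f_t(w):=g_t^{-1}(W_t+w)$. The curve is simple and transient \cite{RS}, and reversible \cite{Zh08}. For a simply connected domain $\Omega$ with two marked prime ends, let $\Upsilon(z)$ be the conformal radius at $z$. Let $S(z):=\sin\arg\varphi(z)$, where $\varphi$ maps the marked domain to $(\HH;0,\infty)$.

\begin{known}\label{kn:sle}
The following hold for $0<\kappa<4$.
\begin{enumerate}[\rm(i),itemsep=0pt]
\item \textnormal{\cite{Bef,LR}} For $\SLE_\kappa$ in $\Omega$ and $\rho\le\dist(z,\partial\Omega)/2$,
\[
\PP[\dist(z,\gamma)\le\rho]\asymp(\rho/\Upsilon(z))^{2-D}S(z)^a .
\]
\item \textnormal{\cite[Thm.~1.1]{RZ}} For $\SLE_\kappa$ in $\HH$ and real $x_1,x_2$, we have $\PP[\dist(x_1,\gamma)\le\rho_1]\le C(\rho_1/|x_1|)^a$ and
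\[
\PP[\dist(x_1,\gamma)\le\rho_1,\ \dist(x_2,\gamma)\le\rho_2]\le C\Big(\frac{\rho_1}{|x_1|}\cdot\frac{\rho_2}{\min(|x_2|,|x_2-x_1|)}\Big)^a .
\]
\item \textnormal{\cite{RS,Bef}} Almost surely, every non-trivial sub-arc has Hausdorff and box dimension $D$.
\item \textnormal{(\cite[Thm.~1.2]{Wer} and the Borel--Cantelli lemma)} For each $\eps>0$ there is a deterministic $N$ such that almost surely, for every $t$ and all small $r$, no annulus with radii $r^{1+\eps}$ and $r$ is crossed $N$ times by $\gamma[0,t]$.
\item \textnormal{\cite{RS,JL}} There is $\beta>0$ such that almost surely, for every $t$, the function $y^{1-\beta}|f_u'(\ii y)|$ is bounded on $\{u\le t,\ y\le1\}$.
\item \textnormal{\cite{TY}} For each capacity-parametrized arc $\alpha$ on $[0,t]$ and each $\eps>0$, the event $\sup_{[0,t]}|\gamma-\alpha|<\eps$ has positive probability.
\end{enumerate}
\end{known}

\subsection{Conformal restriction}

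Let $\mathcal B(K_1,K_2)$ be the mass of the loops in $\HH$ that hit both $K_1$ and $K_2$. Let $\Phi$ be a holomorphic germ at $0$, real on $\RR$, with $\Phi(0)=0$ and $\Phi'(0)=1$. Suppose that it continues analytically, with non-vanishing derivative, along all paths in $\overline\HH$ that avoid a given finite subset of $\HH$. As long as $\Phi(\gamma[0,t])$ is an arc, $\Phi$ is injective in a simply connected neighborhood $U\subset\HH$ of $\gamma[0,t]$. Define $\Theta_t^\Phi$ by \eqref{eq:tip}, with $\Phi(\gamma[0,t])$ in place of $\tilde\alpha$.

\begin{known}[{\cite[Sec.~5]{LSW}, \cite{LW,Law09}}]\label{kn:lsw}
For as long as $\Phi(\gamma[0,t])$ is an arc, the process
\[
M^\Phi_t=(\Theta^\Phi_t)^b\exp\Big(\frac{\cc}{2}\Big[\mathcal B\big(\gamma[0,t],\HH\setminus U\big)-\mathcal B\big(\Phi(\gamma[0,t]),\HH\setminus\Phi(U)\big)\Big]\Big)
\]
is a continuous local martingale. After weighting by it, $\Phi(\gamma)$ is a time-changed $\SLE_\kappa$.
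\end{known}

In the notation of \cite{LSW}, $\Theta_t^\Phi=h_t'(W_t)$. The square bracket equals $-\frac13\int_0^tSh_s(W_s)\dd s$, by the formula of \cite{LW} applied to $U$ and to $\Phi(U)$ and by the chain rule for the Schwarzian derivative.

\section{Development of arcs}\label{sec:dev}

\subsection{Regular and tame arcs}

For an arc $\alpha$, put $d(z):=\dist(z,\alpha)$. Let $R_\rho(z)$ be the diameter of the smallest sub-arc that contains $\alpha\cap\overline B(z,\rho)$, with $R_\rho(z)=0$ if this set is empty. Since $\alpha$ is injective, $R_\rho\to0$ uniformly as $\rho\to0$.

\begin{df}
An arc is \emph{regular} if the following two conditions hold for $\rho\le1$.
\begin{enumerate}[(R1),itemsep=0pt]
\item For some $\theta\in(0,1)$, the area of $\{d\le\rho\}$ is at most $C\rho^\theta$.
\item For each $\eps>0$, a ball of radius $\rho$ meets at most $C_\eps\rho^{-\eps}$ non-overlapping sub-arcs of diameter at least $\rho$.
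\end{enumerate}
It is \emph{tame} if moreover $\theta$ can be chosen so that for every compact set $\Sigma\subset\HH$,
\begin{equation}\label{eq:tame}
\int_\Sigma R_\rho(z)^3\dd^2z\le C_\Sigma\,\rho^{3+\theta}.
\end{equation}
\end{df}

\begin{prop}\label{prop:tame}
Almost surely, all the arcs $\gamma[0,t]$ are regular. If $\kappa<\kappa_*$, they are tame.
\end{prop}

\begin{proof}
Theorem~\ref{kn:sle}(iii) gives (R1) for every $\theta<2-D$. For (R2), cover the ball by $C\rho^{-2\eps}$ balls of radius $(\rho/3)^{1+\eps}$ and apply Theorem~\ref{kn:sle}(iv) to each of them.

Let $\kappa<\kappa_*$, and let $\mathcal N(\rho,R)$ be the number of bottlenecks defined in Appendix~\ref{app:A}, for a compact neighborhood of $\Sigma$. By Proposition~\ref{prop:four} and the Borel--Cantelli lemma, almost surely $\mathcal N(\rho,R)\le C\rho^{\xi-\eps}R^{-6/\kappa}$ for all dyadic $\rho,R$ with $16\rho\le R\le R_\Sigma$. If $\kappa\le2$, this gives $R^3\mathcal N\le C\rho^{3-D-\eps}$. If $\kappa>2$, we use that $\mathcal N$ is an integer:
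\[
R^3\mathcal N\le R^3\mathcal N^{\kappa/2}\le C\rho^{\kappa(\xi-\eps)/2}.
\]
In both cases the exponent of $\rho$ exceeds $1$ for small $\eps$. Multiplying by $\rho^2$ and summing over $R$ bounds the part of \eqref{eq:tame} where $R_\rho\ge C\rho$. The remaining part is bounded by (R1).
\end{proof}

For $w\notin\alpha$, let $\Lambda_w(t)$ be the continuous branch of $\log(1-\alpha_t/w)$ with $\Lambda_w(0)=0$.

\begin{lem}\label{lem:var}
Let $\alpha$ be regular and $\eps>0$. There are $p<2$ and $C$ such that
\begin{equation}\label{eq:var}
\|\alpha\|_{p;[s,t]}\le C(\diam\alpha[s,t])^{1-\eps},\qquad \|\Lambda_w\|_p\le C\,d(w)^{-\eps}
\end{equation}
for all $s<t$ and all $w\notin\alpha$ in a given bounded set. Moreover, for $f\in C_c^\infty(\CC)$,
\begin{equation}\label{eq:green}
\int_0^tf(\alpha_s)\dd\alpha_s=\frac1\pi\int\partial_{\bar w}f(w)\,\Lambda_w(t)\dd^2w .
\end{equation}
\end{lem}

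\begin{proof}
Let $u\le1$. The part of $\alpha$ in a ball of radius $\rho$ is covered by $C\min(u^{-2},(u\rho)^{\theta-2})$ balls of radius $u\rho$. Take a geometric mean of the two bounds, with a small weight on the second, and then apply (R2) with a much smaller exponent. We find $p'<2$ such that the ball meets at most $C\rho^{-\eps}u^{-p'}$ non-overlapping sub-arcs of diameter at least $u\rho$. Summing over $u$ gives the first bound for every $p\in(p',2)$ with $p\ge1$.

If $|\Lambda_w(t)-\Lambda_w(s)|\ge u$, then $\diam\alpha[s,t]\ge cu|\alpha_s-w|$. Summing over the scales of $|\alpha_s-w|$, we see that there are at most $Cd(w)^{-\eps}u^{-p'}$ such non-overlapping intervals. The case $u=1$ bounds the oscillation of $\Lambda_w$ by $Cd(w)^{-\eps}$. The second bound follows, with $2\eps$ in place of $\eps$.

Let $f_j$ be the Cauchy transform of $\one\{d>1/j\}\,\partial_{\bar w}f$. It is holomorphic near $\alpha$, so \eqref{eq:green} holds for $f_j$ by Fubini's theorem. Since $\alpha$ has zero area, $f_j\to f$ in every H\"older norm of exponent less than $1$, and the left-hand sides converge. The right-hand sides converge because $d^{-\eps}$ is locally integrable for $\eps<\theta$.
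\end{proof}

\subsection{Holonomy of a short sub-arc}\label{sec:hol}

\begin{lem}\label{lem:hol}
Let $\alpha$ be any path with $V:=\|\alpha\|_{p;[s,t]}\le1$, where $p<2$, and put $\zeta_u=\alpha_u-\alpha_s$. Then $|X_t-X_s|\le CV$ and
\[
e^{-X_s}(\tilde\alpha_t-\tilde\alpha_s)=\zeta_t+\frac{k(\alpha_s)}2\int_s^t|\zeta_u|^2\dd\zeta_u+O(|\zeta_t|V+V^4).
\]
The integral on the right is $O(V^3)$.
\end{lem}

\begin{proof}
The first and last assertions follow from \eqref{eq:young}. Let $P$ be the entire function with $P(0)=0$, $P'(0)=1$ and $P''(\zeta)/P'(\zeta)=A(\alpha_s)+\partial_zA(\alpha_s)\zeta$. Put $Y_u=X_u-X_s-\log P'(\zeta_u)$. By Taylor's formula and \eqref{eq:young},
\[
Y_u=-\frac{k(\alpha_s)}2\int_s^u\bar\zeta\dd\zeta
\]
up to an error of $p$-variation $O(V^3)$. In particular $\|Y\|_p\le CV^2$. Therefore
\[
e^{-X_s}(\tilde\alpha_t-\tilde\alpha_s)=P(\zeta_t)+\int_s^t(e^{Y}-1)P'(\zeta)\dd\zeta=\zeta_t+\int_s^tY\dd\zeta+O(|\zeta_t|^2+V^4).
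\]
It remains to integrate by parts.
\end{proof}

\begin{cor}\label{cor:bilip}
Suppose that one of $\alpha$ and $\tilde\alpha$ is a tame arc. Then
\begin{equation}\label{eq:bilip}
|\tilde\alpha_t-\tilde\alpha_s|=\big(e^{\sigma(\alpha_s)}+o(1)\big)|\alpha_t-\alpha_s|\qquad\text{uniformly as }|t-s|\to0 .
\end{equation}
In particular, both paths are locally injective. If both are arcs, then $\alpha_s\mapsto\tilde\alpha_s$ is bi-Lipschitz and both are tame.
\end{cor}

\begin{proof}
The two paths agree on an initial time interval. After it, the tame one, say $\hat\alpha$, stays in a compact subset of $\HH$. Let $\rho=|\hat\alpha_t-\hat\alpha_s|$ and $R=\diam\hat\alpha[s,t]$. We have $R_{2\rho}\ge R$ on $B(\hat\alpha_s,\rho)$, so \eqref{eq:tame} gives $R^3\le C\rho^{1+\theta}$. The $p$-variations of $\alpha$ and $\tilde\alpha$ on $[s,t]$ are comparable by \eqref{eq:young}. Hence \eqref{eq:var}, with small $\eps$, gives $V^3=o(\rho)$, and \eqref{eq:bilip} follows from Lemma~\ref{lem:hol}. The last claim follows by compactness, since tameness is preserved by bi-Lipschitz maps between arcs that fix $0$.
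\end{proof}

\subsection{Polyhedral approximation}\label{sec:poly}

From here to the end of Section~\ref{sec:pot}, we fix a tame admissible arc $\alpha\colon[0,1]\to\overline\HH$. We also fix $\eps>0$ much smaller than $\theta$, and the corresponding $p$ from Lemma~\ref{lem:var}.

For $\eta>0$, let $\mathcal Z_\eta$ be the lattice $\eta\ZZ^2$ translated by a uniformly random vector in $[0,\eta]^2$. In this section and the next, probabilities refer to this shift. Almost surely $\mathcal Z_\eta$ misses $\alpha$. Set
\[
K_\eta:=\sum_{w\in\mathcal Z_\eta}\eta^2k(w)(\delta_w+\delta_{\bar w}),\qquad K_0:=(k(w)+k(\bar w))\dd^2w,
\]
and, for $\eta\ge0$,
\[
X^\eta_t:=-\frac1{2\pi}\int\Lambda_w(t)\,K_\eta(\mathrm dw),\qquad \alpha^\eta_t:=\int_0^te^{X^\eta_s}\dd\alpha_s .
\]
Apply \eqref{eq:green} to $A(z)+\overline{A(\bar z)}$, whose second term vanishes in $\overline\HH$. This gives $X^0=X$ and $\alpha^0=\tilde\alpha$. For $\eta>0$, we have $\alpha^\eta=\Phi_\eta(\alpha)$, where
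\[
\Phi_\eta(z)=\int_0^z\prod_w(1-\zeta/w)^{-K_\eta(\{w\})/2\pi}\dd\zeta
\]
is the developing map of a flat metric with cone points. It satisfies the hypotheses of Theorem~\ref{kn:lsw}. We let $\Phi_0$ be the identity.

We need a bounded function that agrees with $\log|\Phi_\eta'|$ near $\alpha$. Let $\chi$ be a smooth cutoff function, equal to $1$ on a large disc containing $\alpha$ and the support of $\sigma$. Put $\sigma_0=\sigma$ and, for $\eta>0$,
\[
\sigma_\eta(z):=-\frac{\chi(z)}{2\pi}\int\log\frac{\max(|z-w|,r_w)}{|w|}\,K_\eta(\mathrm dw),\qquad r_w:=\min(\eta,d(w)/2).
\]
Let $\Sigma\subset\HH$ be a compact neighborhood of the support of $\sigma$. All our errors will be bounded in terms of the measure
\[
m_\eta(\mathrm dw):=d(w)^{-\eps}|K_\eta|(\mathrm dw)+\one_\Sigma(w)\dd^2w .
\]
The purpose of the random shift is that $\EE[m_\eta]=m_0$. By H\"older's inequality and (R1),
\begin{equation}\label{eq:m0}
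m_0(B(z,R))\le CR^{2-4\eps/\theta}.
\end{equation}

\begin{lem}\label{lem:conv}
As $\eta\to0$, we have $\alpha^\eta\to\tilde\alpha$ and $\sigma_\eta|_\HH\to\sigma|_\HH$ uniformly, in probability.
\end{lem}

\begin{proof}
By \eqref{eq:var}, $w\mapsto k(w)(\Lambda_w+\Lambda_{\bar w})$ is Bochner integrable for the $p$-variation norm. Randomly shifted Riemann sums of an integrable function converge in mean to its integral. Indeed, this is clear for continuous functions of compact support, and the expected norm of the sum is at most the $L^1$ norm of the function. Thus $X^\eta\to X$ in $p$-variation, in probability, and the first claim follows.

If $r_w$ is replaced by $\eta$ in the definition of $\sigma_\eta$, we obtain Riemann sums that converge uniformly to $\sigma$ on $\HH$. At a given point, the replacement affects a bounded number of atoms. Each of them contributes at most $C\eta^2|k(w)|d(w)^{-\eps/2}\le C\eta\,m_\eta(\CC)^{1/2}$, which tends to zero in probability.
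\end{proof}

Let $C_0$ be a large absolute constant. For small dyadic $\rho$ and $z\in\rho\ZZ^2$ with $d(z)\le3\rho$, put
\[
e_\rho(z):=\rho^{-1}R^{1-\eps}\,m_\eta(B(z,C_0^2R)),\qquad\text{where }R=R_{C_0\rho}(z)+\rho,
\]
and let $E_\rho$ be the sum of $e_\rho(z)$ over all such $z$. Only points $z$ near $\Sigma$ contribute. By \eqref{eq:m0}, \eqref{eq:tame} and (R1),
\[
\EE[E_\rho]\le C\rho^{-1-\eps-4\eps/\theta}\sum_zR^3\le C\rho^{\theta/2}.
\]
The same bound holds deterministically for $\eta=0$.

Choose $\eps_\eta\to0$ such that both distances in Lemma~\ref{lem:conv} are at most $\eps_\eta$ with probability tending to $1$. Given a large constant $C_*$, call the shift \emph{good} if this event occurs and
\begin{equation}\label{eq:good}
m_\eta(\CC)\le C_*,\qquad E_\rho\le C_*\rho^{\theta/3}\quad\text{for all small dyadic }\rho .
\end{equation}
By Markov's inequality, the shift is good with probability at least $1-C/C_*-o(1)$. To prove convergence in probability, it therefore suffices to fix $C_*$ and prove convergence along good shifts. From now on, either $\eta=0$, or $\eta$ is small and the shift is good. Constants may depend on $\alpha$ and $C_*$, but not on $\eta$ or on the shift.

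\subsection{Extension to a neighborhood}

Let $U_r:=\{z\in\HH\mid d(z)<r\}$, and let $\mathcal Q_r$ be the set of squares of the grid of mesh $r$.

\begin{prop}\label{prop:ext}
There are $r_0>0$ and uniformly bi-Lipschitz, orientation-preserving embeddings $F_\eta\colon U_{r_0}\to\HH$ with the following properties. We have $F_\eta(\alpha_s)=\alpha^\eta_s$, and $F_\eta=\Phi_\eta$ in a fixed neighborhood of $0$. The distortion $\mathsf e_\eta:=\|DF_\eta^{\mathsf T}DF_\eta-e^{2\sigma_\eta}\mathrm{Id}\|$ satisfies
\begin{equation}\label{eq:dist}
\sum_{Q\in\mathcal Q_r}\ \sup_{Q\cap U_r}\mathsf e_\eta\le Cr^{\theta/3},\qquad r\le r_0 .
\end{equation}
In particular, $\alpha^\eta$ is an arc.
\end{prop}

\begin{proof}
We omit $\eta$ from $K,m,X$ and $F$.

\emph{Local models.} For small $\rho$, define a holomorphic function $P_{s,\rho}$ on $B(\alpha_s,\rho)$ by discarding the nearby curvature:
\[
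P_{s,\rho}(\alpha_s)=\alpha^\eta_s,\qquad \log P_{s,\rho}'(z)=X_s-\frac1{2\pi}\int_{|w-\alpha_s|\ge4\rho}\log\frac{z-w}{\alpha_s-w}\,K(\mathrm dw).
\]
The function $X$ is bounded, by \eqref{eq:var} and \eqref{eq:good}. Since $|K|(B(z,u))\le C(u+\eta)^2$, we have
\begin{equation}\label{eq:far}
|\log P'_{s,\rho}-X_s|\le C(\rho+\eta^2).
\end{equation}

Suppose that the sub-arc between $\alpha_s$ and $\alpha_t$ lies in $B(\alpha_s,R)$, and let $\rho\le R$. We claim that on $B(\alpha_t,\rho)$, with $\mathsf m=m(B(\alpha_s,8R))$,
\begin{equation}\label{eq:compare}
|\log P'_{t,\rho}-\log P'_{s,2R}|\le C\mathsf m,\qquad |P_{t,\rho}-P_{s,2R}|\le CR^{1-\eps}\mathsf m .
\end{equation}
On this sub-arc,
\[
Y_u:=X_u-\log P'_{s,2R}(\alpha_u)=-\frac1{2\pi}\int_{B(\alpha_s,8R)}(\Lambda_w(u)-\Lambda_w(s))\,K(\mathrm dw),
\]
so $\|Y\|_p\le C\mathsf m$ by \eqref{eq:var}. Also, $\alpha^\eta_t-P_{s,2R}(\alpha_t)=\int_s^t(e^Y-1)\dd P_{s,2R}(\alpha)$, which is $O(R^{1-\eps}\mathsf m)$ by \eqref{eq:young} and \eqref{eq:var}. This proves \eqref{eq:compare} at $\alpha_t$. When we move from $\alpha_t$ to $z\in B(\alpha_t,\rho)$, the first difference changes by a multiple of the $K$-integral of the bounded function $\log\frac{z-w}{\alpha_t-w}$ over $B(\alpha_s,8R)\setminus B(\alpha_t,4\rho)$. This gives the first bound, and the second follows by integration.

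Next, we claim that on $B(\alpha_s,\rho)\cap\HH$,
\begin{equation}\label{eq:metric}
\big|\log|P'_{s,\rho}|-\sigma_\eta\big|\le C\,m(B(\alpha_s,4\rho)).
\end{equation}
The left-hand side vanishes unless the ball $B=B(\alpha_s,4\rho)$ meets the support of $k$, in which case $m(B)\ge\rho^2$. With $r_w=0$ when $\eta=0$, its value at $z$ is at most
\[
\int_B\Big(\log\frac{5\rho}{|\alpha_s-w|}+\log\frac{5\rho}{\max(|z-w|,r_w)}\Big)|K|(\mathrm dw).
\]
For $\eta=0$ this is $O(\rho^2)$. For $\eta>0$, the first logarithm is at most $Cd(w)^{-\eps}$. In the second, the atoms with $|z-w|\ge\eta/2$ contribute $O(\rho^2)$. There is at most one other atom, and for it the logarithm is at most $Cd(w)^{-\eps}+C\rho^2/\eta^2$. This proves \eqref{eq:metric}.

\emph{Gluing.} Take a Whitney decomposition of $\CC\setminus\alpha$ and a partition of unity $(\phi_Q)$ with $|\nabla\phi_Q|\le C/\diam Q$ \cite[Ch.~VI]{St}. Let $\alpha_{s_Q}$ be a point of $\alpha$ nearest to $Q$, and put $P_Q=P_{s_Q,\,10\dist(Q,\alpha)}$. Near $\alpha$, define
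\[
F=\sum_Q\phi_QP_Q\ \text{ off }\alpha,\qquad F(\alpha_s)=\alpha^\eta_s .
\]
Then $F$ is continuous. There is no curvature near $0$, so all the models there equal $\Phi_\eta$.

Let $\rho\le d(z)<2\rho$, and let $z_\rho\in\rho\ZZ^2$ be nearest to $z$. The squares $Q$ with $z\in\operatorname{supp}\phi_Q$ have $\alpha_{s_Q}\in B(z_\rho,C_0\rho)$. So these points lie on one sub-arc of diameter $R_{C_0\rho}(z_\rho)$, and \eqref{eq:compare} compares all the corresponding $P_Q$ with a single model. Using $\sum\nabla\phi_Q=0$ and \eqref{eq:metric}, we obtain, for each such $Q$,
\begin{equation}\label{eq:DF}
\|DF(z)-P_Q'(z)\|+\mathsf e_\eta(z)\le Ce_\rho(z_\rho).
\end{equation}
The left-hand side of \eqref{eq:dist} is therefore at most $C\sum_{\rho\le r}E_\rho$, and \eqref{eq:dist} follows from \eqref{eq:good}.

\emph{Injectivity.} Let $B=B(\alpha_s,r_1)$. Below, $o(1)$ refers to $r_1\to0$ and $\eta\to0$, uniformly in $s$. By \eqref{eq:far}, \eqref{eq:compare}, \eqref{eq:DF} and \eqref{eq:good}, we have $DF=e^{X_s}+o(1)$ on $B\setminus\alpha$, and $e^{X_t}=e^{X_s}+o(1)$ whenever $\alpha_t\in B$. For two points $\alpha_t,\alpha_u\in B$ at a distance comparable to $\rho$, the same estimates give
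\[
\alpha^\eta_t-\alpha^\eta_u=(e^{X_u}+o(1))(\alpha_t-\alpha_u)+O(\rho E_\rho).
\]
Hence $F(z)-e^{X_s}z$ has Lipschitz constant $o(1)$ on $B$. So for a fixed small $r_1$, the map $F$ is uniformly bi-Lipschitz and orientation-preserving on each such ball. Finally, $\alpha^\eta$ converges uniformly to the arc $\tilde\alpha$. For small $r_0$, points of $U_{r_0}$ that are at least $r_1/2$ apart thus have images at a distance bounded below. Likewise $F(U_{r_0})\subset\HH$.
\end{proof}

\section{Relative Loewner potential}\label{sec:pot}

\subsection{Heat traces}

The following lemma requires no regularity of the boundary. This allows us to use it for the complement of a fractal arc.

\begin{lem}\label{lem:heat}
Let $O\subset\CC$ be bounded and open. Let $G_0,G_1$ be measurable Riemannian metrics on $O$, uniformly comparable to the Euclidean metric, and let $\Delta_0,\Delta_1$ be their positive Dirichlet Laplacians. For $\delta\le\delta'\le2\delta$,
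\[
\Big|\int_\delta^{\delta'}\big(\Tr e^{-t\Delta_1}-\Tr e^{-t\Delta_0}\big)\frac{\mathrm dt}t\Big|\le C\sum_{Q\in\mathcal Q_{\sqrt\delta}}\ \sup_{Q\cap O}\|G_1-G_0\|,
\]
where $C$ depends only on the comparison constant.
\end{lem}

\begin{proof}
Interpolate linearly, with a parameter $u\in[0,1]$, between the two Dirichlet forms and between the two volume measures. Let $\lambda_j$ and $\varphi_j$ be the eigenvalues and orthonormal eigenfunctions. By first-order perturbation theory, the eigenvalues are Lipschitz in $u$, and for almost every $u$ and a suitable eigenbasis,
\[
|\partial_u\lambda_j|\le C\int_O\|G_1-G_0\|\,\big(|\nabla\varphi_j|^2+\lambda_j\varphi_j^2\big).
\]
Also, $|\partial_u\int_\delta^{\delta'}e^{-t\lambda_j}\,\mathrm dt/t|\le\delta e^{-\delta\lambda_j}|\partial_u\lambda_j|$. Extend $\varphi_j$ by zero, and test its equation against $\chi_Q^2\varphi_j$, where $\chi_Q$ is a cutoff for $Q$ supported in the doubled square $2Q$. This gives $\int_Q|\nabla\varphi_j|^2\le C(\lambda_j+1/\delta)\int_{2Q}\varphi_j^2$. Consequently,
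\[
\sum_j\delta e^{-\delta\lambda_j}\int_Q\big(|\nabla\varphi_j|^2+\lambda_j\varphi_j^2\big)\le C\int_{2Q}\sum_je^{-\delta\lambda_j/2}\varphi_j^2\le C .
\]
The last step is Nash's bound $C/t$ for the heat kernel at time $t$ \cite{Dav}. Sum over $Q$ and integrate over $u$.
\end{proof}

\subsection{Existence and approximation of the potential}

\begin{prop}\label{prop:pot}
The limit
\[
\mathcal H^\eta_t:=\lim_{\delta\to0}\big(L_\delta^{\sigma_\eta}(\alpha[0,t])-L^0_\delta(\alpha^\eta[0,t])\big)
\]
exists, and $\mathcal H^\eta_t\to\mathcal H^0_t=\dH(\alpha[0,t])$ as $\eta\to0$, uniformly in $t\in[0,1]$. For $\eta>0$, the number $\mathcal H^\eta_t$ is the square bracket in Theorem~\ref{kn:lsw} for the arc $\alpha[0,t]$ and $\Phi=\Phi_\eta$.
\end{prop}

\begin{proof}
Let $J^\eta_\delta(t)$ be the difference inside the limit. Let $\delta'\in[\delta,2\delta]$ and $r=\delta^{1/2-\eps}$. The quantity $J^\eta_\delta-J^\eta_{\delta'}$ involves only loops whose duration, in the relevant metric, lies in $(\delta,\delta']$. Their Euclidean duration is comparable to $\delta$. Among them, those that hit $\alpha$ and leave $U_r$ have mass at most $C\delta^{-1}e^{-cr^2/\delta}$. The same holds for those that hit $\alpha^\eta$ and leave $F_\eta(U_r)$, since this set contains the $cr$-neighborhood of $\alpha^\eta$ in $\HH$.

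The loops in an open set $O$ with duration in $(\delta,\delta']$ have mass $\int_\delta^{\delta'}\Tr e^{-s\Delta_O}\,\mathrm ds/s$. We apply Lemma~\ref{lem:heat} to $O=U_r$ and to $O=U_r\setminus\alpha[0,t]$, with the metrics $e^{2\sigma_\eta}|\mathrm dz|^2$ and $F_\eta^*|\mathrm dz|^2$. A square of $\mathcal Q_r$ meets at most $Cr^2/\delta$ squares of $\mathcal Q_{\sqrt\delta}$. By \eqref{eq:dist},
\[
|J^\eta_\delta(t)-J^\eta_{\delta'}(t)|\le C\delta^{-1}e^{-cr^2/\delta}+C\delta^{-2\eps}r^{\theta/3}\le C\delta^{\theta/10}.
\]
Thus $J^\eta_\delta(t)$ converges as $\delta\to0$, uniformly in $\eta$ and $t$.

It remains to let $\eta\to0$ at fixed $\delta$. The loops of duration at least $c\delta$ that meet a given bounded set have finite mass, and the loops of any prescribed duration have mass zero. Since $\sigma_\eta\to\sigma$ uniformly, the first term of $J^\eta_\delta(t)$ converges uniformly in $t$. For the second term, note that $L^0_\delta$ is continuous under uniform convergence of paths. Indeed, almost every loop that hits a given non-constant path closes arbitrarily small circuits around a hitting point, so it also hits all sufficiently close paths. Points are polar, which covers constant paths. Hence the second term converges uniformly in $t$ as well.

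For $\eta>0$, the map $\Phi_\eta$ is an isometry from a thin neighborhood $U$ of $\alpha[0,t]$, with the metric $e^{2\sigma_\eta}|\mathrm dz|^2$, onto $\Phi_\eta(U)$. The loops inside these two sets cancel in $J^\eta_\delta(t)$. The remaining masses increase to the two terms in Theorem~\ref{kn:lsw}.
\end{proof}

\subsection{The tip factor}

Let $\Theta^\eta_t$ be the limit \eqref{eq:tip} for the pair $\alpha[0,t]$, $\alpha^\eta[0,t]$.

\begin{prop}\label{prop:tip}
The limit $\Theta^\eta_t\in(0,\infty)$ exists, and $\log\Theta^\eta_t\to\log\Theta^0_t$ as $\eta\to0$, uniformly in $t\in(0,1]$.
\end{prop}

\begin{proof}
We follow the proof of the Teichm\"uller--Wittich theorem, keeping track of uniformity. Let $f_t$ and $f^\eta_t$ be the centered inverse mapping-out functions of the two arcs. The maps $f_t$ are equicontinuous on $\overline\HH$. So $h=(f^\eta_t)^{-1}\circ F_\eta\circ f_t$ is defined on a half-disc around $0$ that does not depend on $t$ or $\eta$. By reflection, it extends to a quasiconformal map of a disc, with $h(0)=0$.

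The Beltrami coefficient of $h$ satisfies $|\mu|\le C\,\mathsf e_\eta\circ f_t$ in the half-disc, and it vanishes where $f_t$ is close to $0$. At the other points of $U_{r_0}$, the distance to $\RR\cup\alpha[0,t]$ is at least $d$, provided that $r_0$ is small. Koebe's theorem and \eqref{eq:dist} give
\[
\int_{|w|<y}\frac{|\mu(w)|}{|w|^2}\dd^2w\le\int_{|w|<y}\frac{|\mu(w)|}{(\Im w)^2}\dd^2w\le C\int_{U_{r(y)}}\frac{\mathsf e_\eta(z)}{d(z)^2}\dd^2z\le C\,r(y)^{\theta/3},
\]
where $r(y)\to0$ as $y\to0$. We also have $\sup_{|w|<y}|\mu|\le Cr(y)^{\theta/3}$.

By the first bound, the image of the annulus $\{y'<|w|<y\}$ has modulus $\log(y/y')+o(1)$ as $y\to0$, uniformly in $y'<y$ \cite[Sec.~V.6]{LV}. By the second bound and compactness of quasiconformal maps, $|h(w)|=(1+o(1))h(|w|)$ as $w\to0$. It follows that $\log(|h(w)|/|w|)$ has a finite limit as $w\to0$, uniformly in $t$ and $\eta$. Taking $w$ real shows that this limit is $\log\Theta^\eta_t$.

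For fixed small $y$, the number $h(y)-h(-y)$ is, up to normalization, the harmonic measure from infinity of a boundary arc of $\HH\setminus\alpha^\eta[0,t]$. It converges as $\eta\to0$, uniformly in $t$, to a limit bounded away from zero. This is because $\alpha^\eta$ converges uniformly to the arc $\tilde\alpha$ and $\Phi_\eta$ converges to the identity near $0$; see \cite[Cor.~2.4]{Pom}. The two limits can therefore be exchanged.
\end{proof}

\section{Rolling of SLEs}\label{sec:roll}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Local injectivity follows from Proposition~\ref{prop:tame} and Corollary~\ref{cor:bilip}. It implies that $\gamma[0,t]$ is admissible if and only if $t<T$. Propositions~\ref{prop:pot} and~\ref{prop:tip} show that \eqref{eq:M} defines a positive continuous function $M$ along every tame admissible arc, as a uniform limit of continuous functions. Take the lattice shifts independent of $\gamma$. For every random time $\tau<T$ determined by $\gamma$, we obtain that $\Phi_\eta(\gamma)$ remains an arc beyond time $\tau$ with probability tending to $1$, and that
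\begin{equation}\label{eq:ucp}
\sup_{t\le\tau}\big(|M^{\Phi_\eta}_t-M_t|+|\Phi_\eta(\gamma_t)-\tilde\gamma_t|\big)\longrightarrow0\quad\text{in probability.}
\end{equation}

For $j>e^{\|\sigma\|_\infty}$, let $\mathcal A_j$ be the set of capacity-parametrized tame admissible arcs $\alpha[0,t]$, with $t\le j$, such that for all $s,u\le t$,
\[
M_u\le j,\qquad|\tilde\alpha_u-\tilde\alpha_s|\ge|\alpha_u-\alpha_s|/j,\qquad\Im\tilde\alpha_u\ge\Im\alpha_u/j .
\]
By Corollary~\ref{cor:bilip}, these sets increase to the set of all tame admissible arcs. By \eqref{eq:bilip} and continuity,
\begin{equation}\label{eq:open}
\gamma[0,t]\in\mathcal A_j\quad\Longrightarrow\quad\gamma[0,t']\in\mathcal A_{2j}\ \text{ for some }t'>t .
\end{equation}
Let $\tau_j=\sup\{t\mid\gamma[0,t]\in\mathcal A_j\}$. The conditions are closed, so $\gamma[0,\tau_j]\in\mathcal A_j$ and $\tau_j<T$.

By \eqref{eq:ucp}, there are stopping times $\tau_j^\eta\le\tau_j$, equal to $\tau_j$ with probability tending to $1$, up to which $M^{\Phi_\eta}$ is defined and at most $j+1$. The stopped processes are bounded martingales. Hence $M_{t\wedge\tau_j}$ is a martingale, and the probability measures $M^{\Phi_\eta}_{\tau^\eta_j}\cdot\PP$ converge in total variation to $\QQ_j:=M_{\tau_j}\cdot\PP$.

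Continue the driving function of $\Phi_\eta(\gamma[0,\tau_j^\eta])$ by the increments of an independent copy of $\sqrt\kappa B$. By Theorem~\ref{kn:lsw}, under the weighted measure the result has the law of $\sqrt\kappa B$. When arcs converge uniformly to an arc, their capacities and driving functions converge. Letting $\eta\to0$, we conclude that under $\QQ_j$, on an enlarged probability space, $\tilde\gamma[0,\tau_j]$ is an initial segment of an $\SLE_\kappa$ curve $\Gamma$. Equivalently, $\gamma[0,\tau_j]$ is an initial segment of $\Gamma^\sigma$.

Under $\QQ_j$, the event $\{t\le\tau_j\}$ thus implies $\Gamma^\sigma[0,t]=\gamma[0,t]\in\mathcal A_j$. Under $\QQ_{2j}$, the event $\{\Gamma^\sigma[0,t]\in\mathcal A_j\}$ implies $t\le\tau_{2j}$. Otherwise we would have $\gamma[0,\tau_{2j}]\in\mathcal A_j$, contrary to \eqref{eq:open}. Therefore
\[
\EE\big[M_t\Psi(\gamma[0,t]);\,t\le\tau_j\big]\le\EE\big[\Psi(\gamma^\sigma[0,t]);\,\gamma^\sigma[0,t]\in\mathcal A_j\big]\le\EE\big[M_t\Psi(\gamma[0,t]);\,t\le\tau_{2j}\big].
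\]
The events $\{t\le\tau_j\}$ increase to $\{t<T\}$. For $t<T^\sigma$, the development of the arc $\gamma^\sigma[0,t]$ is an initial segment of SLE, so $\gamma^\sigma[0,t]$ is tame by Corollary~\ref{cor:bilip}. Hence the events in the middle increase to $\{t<T^\sigma\}$. Monotone convergence gives \eqref{eq:main}.
\end{proof}

\section{Self-intersections above the threshold}\label{sec:sharp}

In this section $\kappa_*<\kappa<4$. Fix $q$ and $\eps>0$ with $q>\xi$ and $2q<(1-2\eps)(D-\eps)$. Fix also times $0<t_0<t_1$ and a large constant $C_*$. For a small number $r$, let $\mathcal G_t$ be the event that
\begin{enumerate}[(G1),itemsep=0pt]
\item $t\le t_1$, and $|k(\gamma_u)|\ge1/C_*$ for $t_0\le u\le t$;
\item $\|\gamma\|_{p;[s,u]}\le C_*(\diam\gamma[s,u])^{9/10}$ for $s<u\le t$;
\item $y|f_u'(\ii y)|\le C_*y^\beta$ for $u\le t$ and $y\le1$;
\item no annulus with radii $r^{5/2}$ and $r^2$ is crossed $N$ times by $\gamma[0,t]$.
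\end{enumerate}
Here $p<2$, $\beta$ and $N$ are the deterministic numbers given by Lemma~\ref{lem:var} and Theorem~\ref{kn:sle}. The events $\mathcal G_t$ are adapted and decrease in $t$. No constant below depends on $r$.

\begin{prop}\label{prop:trial}
For some sequence of values $r\to0$, the following holds. Let $\tau\ge t_0$ be a finite stopping time, and let $\tau'$ be the first later time at which $\gamma$ leaves $B(\gamma_\tau,r^{1-2\eps})$. Given $\gamma[0,\tau]$, with probability at least $cr^{2q}/\log(1/r)$, either $\mathcal G_{\tau'}$ fails or $\tilde\gamma$ is not injective on $[\tau,\tau']$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $\tau_0=t_0$ and $\tau_{j+1}=\tau_j'$, and let $n=\lfloor r^{-(1-2\eps)(D-\eps)}\rfloor$. By Proposition~\ref{prop:trial} and the choice of $q$, the probability that $\mathcal G_{\tau_n}$ holds and $\tilde\gamma$ is injective on $[t_0,\tau_n]$ tends to zero along the sequence. By Theorem~\ref{kn:sle}(iii), almost surely $\tau_n\le t_1$ for all small $r$. On the event that $k\ne0$ on $\gamma[t_0,t_1]$, almost surely there is an integer $C_*$ for which $\mathcal G_{t_1}$ holds for all small $r$. So on this event, $\tilde\gamma$ is almost surely not injective on $[t_0,t_1]$. Now let $t_0,t_1$ range over the rationals.
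\end{proof}

\subsection{Two lemmas}

\begin{lem}\label{lem:moment}
Assume $\mathcal G_t$. Let $s<t$ satisfy $\diam\gamma[s,t]\le Cr$ and $|\gamma_t-\gamma_s|\le Cr^3$. Let $n(w)$ be the winding number around $w$ of $\gamma[s,t]$, closed by a straight segment. Then $|n|\le N$ outside $B(\gamma_s,r^2)$, and
\[
e^{-X_s}(\tilde\gamma_t-\tilde\gamma_s)=\gamma_t-\gamma_s+v+o(r^3),\qquad v:=\ii\,k(\gamma_s)\int_{|w-\gamma_s|>r^2}n(w)(w-\gamma_s)\dd^2w .
\]
\end{lem}

\begin{proof}
Each excursion of $\gamma[s,t]$ from $\overline B(\gamma_s,r^{5/2})$ can be closed inside this ball to a Jordan curve. By (G4), fewer than $N$ of the excursions leave $B(\gamma_s,r^2)$. This bounds $n$.

In Lemma~\ref{lem:hol}, we have $V\le Cr^{9/10}$, so the error is $o(r^3)$. Split the integrand $|\zeta|^2$ with a smooth cutoff that equals $1$ for $|\zeta|\le r^2$ and $0$ for $|\zeta|\ge2r^2$. The inner part has Lipschitz constant $Cr^2$, so it contributes $O(r^2V^2)=o(r^3)$. By \eqref{eq:green} for the closed curve, the outer part contributes $2\ii\int_{|w-\gamma_s|>r^2}n(w)(w-\gamma_s)\dd^2w+O(r^6)$.
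\end{proof}

\begin{lem}\label{lem:confine}
Fix $C_1\ge1$ and $p_0>0$. Let $\tau$ be a stopping time at which \textnormal{(G1)} and \textnormal{(G3)} hold. Let $y\le C_1$ and $\rho\le1$ be determined by $\gamma[0,\tau]$, and suppose that $u|f_\tau'(\ii u)|\le C_1\rho$ for all $u\le y$. With conditional probability at least $1-p_0$, the curve stays within distance $C\rho^{1-\eps}$ of $\gamma_\tau$ until $f_\tau^{-1}(\gamma)$ leaves $B(0,C_1y)$.
\end{lem}

\begin{proof}
Put $\eps'=\eps\beta/2$. Since $a>1$, Theorem~\ref{kn:sle}(ii) and a union bound give $C$ such that, with probability at least $1-p_0$, all points $w$ of $f_\tau^{-1}(\gamma[\tau,\infty))$ with $|w|\le C_1y$ satisfy $\Im w\ge|w|(|w|/y)^{\eps'}/C$. The two bounds on the derivative give $u|f'_\tau(\ii u)|\le C\rho^{1-\eps}u^{\eps\beta}$ for $u\le C_1y$. Hence $|f_\tau(\ii|w|)-\gamma_\tau|\le C\rho^{1-\eps}$. By Koebe's distortion theorem,
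\[
|f_\tau(w)-f_\tau(\ii|w|)|\le C|w|\,|f_\tau'(\ii|w|)|\,(|w|/\Im w)^2\le C\rho^{1-\eps}.\qedhere
\]
\end{proof}

\subsection{Creating a double point}

We make the curve draw a loop that comes back to a prescribed small disc next to its own past. The shape of the loop is chosen so that the development moves a piece of the past into this disc, where the curve then crosses it.

\begin{proof}[Proof of Proposition~\ref{prop:trial}]
Let $t_*$, $L$ and $\mathcal R_\lambda$ be as in Lemma~\ref{lem:rich}. Let $\lambda\to0$ along the sequence given there, and put $r=c_1\lambda^{1/2}$. We choose small constants in the order $\delta,\delta_1,\delta_2,c_1$. We describe five consecutive steps, and we may assume throughout that $\mathcal G$ has not yet failed.

\emph{Step 1: a smooth tip.} Let $y<1$ be the smallest height with $y|f'_\tau(\ii y)|=r$. It exists for small $r$, by (G3) and since $|f'_\tau(\ii)|\ge c$. By Theorem~\ref{kn:sle}(vi) and Lemma~\ref{lem:confine}, with probability at least $c$, the curve $y^{-1}f_\tau^{-1}(\gamma)$ follows the segment $[0,2\ii]$ with any prescribed precision, while $\gamma$ stays within $Cr^{1-\eps}$ of $\gamma_\tau$. The centered inverse mapping-out function $\varphi_1$ of this piece is then uniformly close to $\sqrt{w^2-4}$ \cite[Cor.~2.4]{Pom}. Put $\psi_1(w)=f_\tau(y\varphi_1(\delta_1w))$. If $\delta_1$ and then the precision are small enough, Koebe's theorem gives
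\begin{equation}\label{eq:square}
|\psi_1(w)-\psi_1(0)-\omega w^2|\le\delta|\omega|\quad\text{for }w\in\overline\HH,\ |w|\le3,\qquad\omega:=-\tfrac{\ii}4\delta_1^2\,yf'_\tau(2\ii y).
\end{equation}
Note that $|\omega|\asymp r$.

\emph{Step 2: a supply of targets.} In the coordinate $\psi_1$, run the curve for capacity time $\delta_2^2t_*$. The new uniformizing map is $\psi_2(w)=\psi_1(\delta_2\varphi_2(w/\delta_2))$, where $\varphi_2$ has the law of $f_{t_*}$. We require that the driving function of $\varphi_2$ is bounded by $L$. Then $|\varphi_2(w)-w|\le C$, so for small $\delta_2$, the map $\psi_2$ is within $2\delta|\omega|$ of $\psi_1(0)+\omega w^2$ for $|w|\le2$.

Let $w\in\mathcal R_\lambda$, this set being defined from $\varphi_2$, and put $z=\psi_2(\delta_2w)$. The point $\varphi_2(w)$ lies in a fixed compact subset of $\HH$. By Koebe's theorem, the distance from $z$ to the boundary was comparable to $r$ before this step, and it is comparable to $r\lambda$ after it. A nearest boundary point $z^*$ therefore lies on the piece just drawn.

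For $1\le j\le38$, let $\mathcal S_j$ be the sector $\{|w|<1,\ j\pi/40<\arg w<(j+1)\pi/40\}$, and let $\mathcal S_j^2$ be its image under squaring. Put
\[
v_j:=-\ii\,k(\gamma_\tau)\,\omega|\omega|^2\int_{\mathcal S_j^2}\zeta\dd^2\zeta .
\]
These vectors have a common length $4\varrho\asymp r^3$, and every direction is within $\pi/10$ of one of them. For small $c_1$, we have $4\varrho\le|z-z^*|\le C\varrho$. Assign to $w$ an index $j$ such that the angle between $-v_j$ and $z-z^*$ is at most $\pi/10$, and let
\[
z':=z^*-v_j .
\]
Then $B(z',2\varrho)\subset B(z,|z-z^*|)$. So the distance from $z'$ to the boundary lies in $[2\varrho,4\varrho]$, and $z'$ is at a bounded hyperbolic distance from $z$. We call $\overline B(z',\varrho)$ a \emph{target}.

The points of $\mathcal R_\lambda$ have height at most $C\lambda^{1/2}$, because $|\varphi_2'(w)|\ge c\Im w$. Those of height below a large power of $\lambda$ contribute at most $\lambda^q/2$ to the integral in Lemma~\ref{lem:rich}, since $a>1$. Split the others into $O(\log(1/r))$ classes according to their dyadic height and their index. Select a class with the largest contribution, say with height $h$ and index $j$, and take a maximal $h$-separated subset of it. We obtain targets $B_1,\dots,B_n$ with
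\begin{equation}\label{eq:supply}
\EE[nh^a]\ge c\,r^{2q}/\log(1/r).
\end{equation}
Here the expectation is over Step 2, and $n=0$ if the requirement on the driving function fails.

\emph{Step 3: the loop.} In the coordinate $\psi_2$, fix an arc of the following form. It runs vertically from $0$ to $\ii\delta$. It then stays outside $B(0,\delta)$ and follows $\partial\mathcal S_j$ clockwise, within distance $3\delta$. Finally, it descends vertically to $(3+\ii)\delta_2$. With probability at least $c$, the curve follows this arc with a precision much finer than $\delta_2$.

Map the resulting domain to $(\HH;0,\infty)$ so that $\delta_2$ goes to $1$. As $\delta_2$ and the relative precision tend to zero, the domain scaled by $1/\delta_2$ converges to the first quadrant slit along the ray $3+\ii[1,\infty)$. Its marked points are the tip of the ray and the end at infinity to the right of the ray. The end at infinity between the ray and the imaginary axis corresponds to a point $x_*\in(0,1)$.

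Thus, in the new coordinate, the centers of the targets are points $x_i+\ii h_i$ with $h_i\asymp h$. The $x_i$ lie in a fixed compact subinterval of $(x_*,\infty)$, and every interval of length $h$ contains a bounded number of them. To leave $\psi_2(B(0,\delta)\cap\HH)$, the curve must cross the circle $\{|w|=\delta\}$ either between the two vertical segments or to their right. Let $C_2$ be a large absolute constant. By extremal length, for small $\delta_2$ the first of these crosscuts is mapped into $B(x_*,1/C_2)$, and the second is mapped outside $B(0,C_2)$.

\emph{Step 4: hitting a target.} Let $s_0$ be a small absolute constant. Let $\mathcal E_i$ be the event that the curve hits $B_i$ before leaving $\psi_2(B(0,\delta)\cap\HH)$, and that $S\ge s_0$ at the center of $B_i$ at this moment. By Theorem~\ref{kn:sle}(i), the curve hits the concentric disc of radius $\varrho/2$ with probability at least $ch_i^a$. If it does so and $\mathcal E_i$ fails, one of three things happens.
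\begin{itemize}[itemsep=0pt]
\item We have $S<s_0$ when $B_i$ is first hit. This has probability at most $Ch_i^as_0^a$.
\item In the new coordinate, the curve also hits $B(x_*,1/C_2)$. By Theorem~\ref{kn:sle}(ii), this has probability at most $C(h_i/C_2)^a$.
\item In the new coordinate, the curve reaches radius $C_2$ before hitting $B_i$. At that moment $S\le Ch_i/C_2$, because a Brownian motion from $x_i+\ii h_i$ must reach radius $C_2$ in order to hit the far side of the curve. So this has probability at most $C(h_i/C_2)^a$.
\end{itemize}
The constants in these four bounds depend only on $\kappa$. Hence $\PP[\mathcal E_i]\ge ch^a$. By Theorem~\ref{kn:sle}(ii) and since $a>1$,
\[
\sum_{i'}\PP[\mathcal E_i\cap\mathcal E_{i'}]\le Ch^a\sum_{l\ge1}l^{-a}\le Ch^a .
\]
The second moment method gives $\PP[\bigcup_i\mathcal E_i]\ge cnh^a$.

On this event, let $t$ be the first time at which some $\mathcal E_i$ is realized. Let $z'$ and $z^*=\gamma_s$ be the points attached to this target. By \eqref{eq:square}, the loop $\gamma[s,t]$ follows the boundary of $\gamma_s+\omega\mathcal S_j^2$ clockwise, within distance $C\delta|\omega|$, where $C$ is absolute. Away from this boundary, its winding number is $-1$ inside and $0$ outside. Near the boundary, we use the bound $|n|\le N$ of Lemma~\ref{lem:moment}. Since $k(\gamma_s)=(1+o(1))k(\gamma_\tau)$, the vector $v$ of that lemma satisfies
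\[
|v-v_j|\le(CN\delta+o(1))\varrho\le\varrho/10 ,
\]
provided that $\delta$ was chosen small enough.

\emph{Step 5: crossing.} We view the developed curve through the similarity $\Xi(\zeta)=\gamma_t+e^{-X_t}(\zeta-\tilde\gamma_t)$. Follow $\gamma$ backwards from time $s$ until it reaches distance $2\varrho$ from $\gamma_s$. For these times $u$, Lemmas~\ref{lem:hol} and~\ref{lem:moment} give
\[
\Xi(\tilde\gamma_u)=\gamma_u-v+o(r^3).
\]
Since $z'=\gamma_s-v_j$, this part of $\Xi(\tilde\gamma)$ contains a path $\mathcal C$ that crosses the annulus $\mathcal O=\{\varrho/5\le|\zeta-z'|\le\varrho/2\}$. On the other hand, for $u>t$, Lemma~\ref{lem:hol} gives
\[
\Xi(\tilde\gamma_u)=\gamma_u+o(r^3)\qquad\text{as long as }\gamma[t,u]\subset B(\gamma_t,r^2).
\]

Consider two Archimedean spirals around $z'$, running from radius $0.6\varrho$ to radius $0.15\varrho$, whose arguments change by $+10\pi$ and $-10\pi$ across $\mathcal O$. Choose the one that turns in the direction opposite to $\mathcal C$, with both paths oriented inwards. Two crossings of an annulus whose changes of argument differ by more than $4\pi$ must meet. So every path that follows the chosen spiral within $\varrho/100$ meets $\mathcal C$.

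At time $t$, the disc $B(z',\varrho)$ is untouched, its boundary contains the tip, and $S(z')\ge s_0$. Let $y=|f_t^{-1}(z')|$. The maps $\zeta\mapsto y^{-1}f_t^{-1}(z'+\varrho\zeta)$ lie in a compact family of univalent maps from the unit disc to $\HH$. By Theorem~\ref{kn:sle}(vi) and compactness, with probability at least $c$, a sub-arc of $\gamma$ follows the spiral within $\varrho/200$ before $f_t^{-1}(\gamma)$ leaves $B(0,Cy)$. By the Gehring--Hayman theorem \cite[Sec.~4.5--4.6]{Pom}, the hyperbolic geodesic from $\gamma_t$ to $z'$ has length at most $C\varrho$. So Lemma~\ref{lem:confine} applies with $\rho=\varrho$, and we may also require that the curve stays in $B(\gamma_t,r^2)$ during this time. Then $\tilde\gamma$ has a double point.

All five steps take place within distance $Cr^{1-\eps}$ of $\gamma_\tau$, hence before $\tau'$. Multiplying the probabilities and using \eqref{eq:supply} completes the proof.
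\end{proof}

\appendix

\section{Estimate of SLE bottlenecks}\label{app:A}

Let $\mathcal V(z,\rho,R)$ be the event that $\gamma$ visits $\overline B(z,\rho)$, then reaches distance $R$ from $z$, and then visits $\overline B(z,\rho)$ again. Fix a compact set $\Sigma\subset\HH$ and put $R_\Sigma=\dist(\Sigma,\RR)/10$. Let $\mathcal N(\rho,R)$ be the number of points $z\in\Sigma\cap\rho\ZZ^2$ for which $\mathcal V(z,\rho,R)$ occurs.

\begin{prop}\label{prop:four}
Let $\kappa\le3$. For $16\rho\le R\le R_\Sigma$, we have $\EE[\mathcal N(\rho,R)]\le C\rho^\xi R^{-6/\kappa}$.
\end{prop}

\begin{proof}
\emph{A martingale for both ends.} Let $z,w$ be two points of a domain with two marked prime ends. Map the domain to the unit disc so that $z$ goes to $0$. Let $\omega$ be the image of $w$, and let $\zeta_1,\zeta_2$ be the images of the prime ends. Put $\nu=(6-\kappa)/\kappa\ge1$ and $u=(12-\kappa)/\kappa$, and define
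\[
\mathcal M:=\Upsilon(z)^{-2-\xi}\,\Upsilon(w)^{-\nu}\,S(w)^a\Big(\frac{|\omega-\zeta_1||\omega-\zeta_2|}{|\omega|}\Big)^u .
\]
Under the Loewner flow, write $Z=g_t(z)-W_t$ and $Z'=g_t(w)-W_t$. The bracket equals $4(\Im Z)^2|Z'|/(|Z||Z-Z'||Z-\overline{Z'}|)$. Hence $\mathcal M$ is a constant multiple of
\[
|g_t'(z)|^{2+\xi}(\Im Z)^{(12-\kappa)^2/8\kappa}|Z|^{-u}\cdot|g_t'(w)|^\nu(\Im Z')^{2/\kappa}|Z'|^{4/\kappa}\cdot\big(|Z-Z'||Z-\overline{Z'}|\big)^{-u}.
\]
This is the local martingale of \cite[Thm.~6]{SW} with force points $z,w$ of weights $\kappa-12$ and $4$. Since $\mathcal M$ is symmetric in the two prime ends, it is also a local martingale for the reversed curve.

\emph{Bottlenecks that contain no narrower one.} Fix $\delta\le1/2$ with $\delta^\xi\le1/4$. Let $R/2\le R'\le R-4\rho$, and let $z$ be within $R_\Sigma$ of $\Sigma$. Let $\mathcal V^*$ be the event that $\mathcal V(z,\rho,R)$ occurs, but $\mathcal V(z',\delta\rho,R')$ fails for every $z'\in\delta\rho\ZZ^2\cap B(z,2\rho)$. We claim that
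\begin{equation}\label{eq:star}
\PP[\mathcal V^*]\le C\,\frac R{R-R'}\Big(\frac\rho R\Big)^{2+\xi}R^{2-D}.
\end{equation}
Let $w$ range over the annulus $\mathcal O=\{(R+R')/2\le|w-z|\le R\}$. Run $\gamma$ until it hits $\overline B(z,2R)$. This happens with probability at most $CR^{2-D}$, and at that time $\mathcal M\le CR^{-2-\xi-\nu}$ by Koebe's theorem. Continue until $\gamma$ hits $\overline B(z,\rho)$, and then run the reversed curve until it hits this disc too. We call the two pieces \emph{arms}, and we write $\Omega$ for their complement in $\HH$. By reversibility and the domain Markov property, the rest $\gamma'$ of the curve is an $\SLE_\kappa$ in $\Omega$ between the two tips. Optional stopping, applied twice, gives
\begin{equation}\label{eq:stop}
\EE[\mathcal M_\Omega;\ \gamma\text{ hits }B(z,\rho)]\le CR^{2-D}R^{-2-\xi-\nu}.
\end{equation}

We show that on $\mathcal V^*$, we have $|\omega-\zeta_1|,|\omega-\zeta_2|\ge c_0$ for all $w\in\mathcal O\cap\Omega$, where $c_0>0$ depends only on $\delta$. Suppose, for instance, that $|\omega-\zeta_1|<c_0$. In the disc coordinate, the function $\rho/(\,\cdot-z)$ is univalent and bounded on $\{|\zeta|\ge1/2\}$. By the length--area inequality, some circular crosscut centered at $\zeta_1$, with radius in $[c_0,\sqrt{c_0}]$, has an image of length at most $C/\sqrt{\log(1/c_0)}$ under this function. The corresponding crosscut $\mathcal C$ of $\Omega$ separates $w$ from $z$, and it meets the radius of $B(z,\rho)$ that ends at the first tip. For small $c_0$, it therefore has length at most $\delta\rho/12$. Since its ends are outside $B(z,\rho)$, it lies within $\delta\rho/6$ of that tip.

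Let $B$ be the closed ball of radius $\delta\rho/4$ around the first tip. If the second arm meets $B$, then $\gamma$ visits $B$ both before and after reaching distance $R$ from $z$. Otherwise, both ends of $\mathcal C$ lie on the first arm. Then $\mathcal C$ and the sub-arc between its ends form a Jordan curve that separates $w$ from $z$. This curve misses the second arm and the radius that ends at the second tip, so $z$ lies outside it. Hence $w$ lies inside, and the sub-arc reaches distance $|w-z|\ge R'+2\rho$ from $z$. In both cases, $\mathcal V(z',\delta\rho,R')$ occurs for a lattice point $z'$ nearest to the first tip, which contradicts $\mathcal V^*$.

Since $\Upsilon(z)\le4\rho$, it follows that if the arms are compatible with $\mathcal V^*$, then
\begin{equation}\label{eq:dom}
S(w)^a\,\Upsilon(w)^{-1}\le CR^{\nu-1}\rho^{2+\xi}\mathcal M_\Omega\qquad\text{for all }w\in\mathcal O\cap\Omega .
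\end{equation}
Here we used $\nu\ge1$ and $\Upsilon(w)\le CR$. On $\mathcal V^*$, the curve $\gamma'$ meets every circle around $z$ in $\mathcal O$. Integrating in polar coordinates gives
\[
\int_{\mathcal O\cap\Omega}\one\{\dist(w,\gamma')\le\tfrac12\dist(w,\partial\Omega)\}\,\Upsilon(w)^{-1}\dd^2w\ge c(R-R').
\]
Given the arms, the indicator has expectation at most $CS(w)^a$. Markov's inequality, \eqref{eq:dom} and \eqref{eq:stop} now give \eqref{eq:star}.

\emph{Conclusion.} Put $\rho_j=\delta^j\rho$ and $R_j=(1+2^{-j})R/2$. Suppose that $\mathcal V(z_j,\rho_j,R_j)$ occurs. Then either the event $\mathcal V^*$ with parameters $(z_j,\rho_j,R_j,R_{j+1})$ occurs, or $\mathcal V(z_{j+1},\rho_{j+1},R_{j+1})$ occurs for some $z_{j+1}\in\rho_{j+1}\ZZ^2\cap B(z_j,2\rho_j)$. Start from a point $z_0$ counted by $\mathcal N(\rho,R)$. The chain must stop, because $\gamma$ is simple and transient. It stays within $4\rho$ of $z_0$, so each final point arises from a bounded number of starting points. Hence
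\[
\EE[\mathcal N(\rho,R)]\le C\sum_{j\ge0}\rho_j^{-2}\,2^j\Big(\frac{\rho_j}R\Big)^{2+\xi}R^{2-D}\le C\rho^\xi R^{-\xi-D}.\qedhere
\]
\end{proof}

\section{A divergent moment}\label{app:B}

For $t_*,\lambda>0$, put
\[
\mathcal R_\lambda:=\big\{x+\ii y\ \big|\ 1\le x\le2,\ 0<y\le1,\ \Im f_{t_*}(x+\ii y)\ge1,\ \lambda\le y|f_{t_*}'(x+\ii y)|<2\lambda\big\}.
\]

\begin{lem}\label{lem:rich}
Let $\kappa<4$. There are $t_*$ and $L$ such that for every $q>\xi$ and infinitely many small dyadic $\lambda$,
\[
\EE\Big[\int_{\mathcal R_\lambda}y^{a-2}\dd x\dd y\ ;\ \sup_{[0,t_*]}|W|\le L\Big]\ge\lambda^q .
\]
\end{lem}

\begin{proof}
We use the reverse flow and a derivative martingale of the type introduced in \cite{RS}. Let $U_s=W_{t_*-s}-W_{t_*}$. Then $f_{t_*}(z)=Z_{t_*}$, where $Z=\mathsf X+\ii\mathsf Y$ solves $\mathrm dZ=-2Z^{-1}\mathrm ds-\mathrm dU$ with $Z_0=z=x+\ii y$. By It\^o's formula,
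\[
\mathsf N_s=|\partial_zZ_s|^{-\xi}\,\mathsf Y_s^{-\vartheta}\,|Z_s|^{(\kappa-4)/\kappa},\qquad\vartheta=\frac{(4-\kappa)^2}{8\kappa},
\]
is a local martingale. For fixed $z$ it is bounded on $[0,t_*]$, because $y\le\mathsf Y_s\le\sqrt{1+4t_*}$ and $|\partial_zZ_s|\ge y/\mathsf Y_s$. Under the measure $\QQ$ weighted by $\mathsf N/\mathsf N_0$, there is a Brownian motion $B'$ with
\[
\mathrm d\mathsf X=(\kappa-6)\frac{\mathsf X}{|Z|^2}\dd s-\sqrt\kappa\dd B',\qquad\mathrm d\mathsf Y=\frac{2\mathsf Y}{|Z|^2}\dd s .
\]
So $\mathsf X^2-(3-\kappa/2)\mathsf Y^2+(12-3\kappa)s$ is a $\QQ$-martingale. For large $t_*$, the mean of $\mathsf Y_{t_*}^2$ is therefore at least $2$, and $\QQ[\mathsf Y_{t_*}\ge1]\ge1/(1+4t_*)$, uniformly in $x\in[1,2]$ and $y\le1$.

Moreover, $\mathsf X^2-\kappa s$ is a supermartingale, and $U$ is a linear combination of $\mathsf X-x$ and $B'$. For large $L$, the event
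\[
\mathcal E=\Big\{\mathsf Y_{t_*}\ge1,\ \sup_{[0,t_*]}(|\mathsf X|+|U|)\le L/2\Big\}
\]
thus has $\QQ$-probability at least $c$. On $\mathcal E$, we have $\sup|W|\le L$ and $\mathsf N_{t_*}\asymp|f_{t_*}'(z)|^{-\xi}$. Hence $\EE[|f'_{t_*}(z)|^{-\xi};\mathcal E]\ge cy^{-\vartheta}$.

Let $I_\lambda$ be the expectation in the statement. Since $a-2-\xi-\vartheta=-1$,
\[
\sum_\lambda\lambda^{-\xi}I_\lambda\ge c\int_0^1y^{a-2-\xi-\vartheta}\dd y=\infty .
\]
Each $I_\lambda$ is finite, and $I_\lambda=0$ for large $\lambda$. If $I_\lambda<\lambda^q$ held for all small $\lambda$, the sum would converge.
\end{proof}

\end{document}
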